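\documentclass{amsart}
\title[Legendrian representatives yield taut foliations]{Legendrian representatives of fibered strongly quasipositive knots yield taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain} \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{%
	\newenvironment{rep#1}[1]{%
		\def\rep@title{#2 \ref{##1}}%
		\begin{rep@theorem}}%
		{\end{rep@theorem}}}
\makeatother
\newreptheorem{theorem}{Theorem}
\newreptheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tb}{\operatorname{tb}}
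\newcommand{\TB}{\overline{\operatorname{tb}}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
We use convex surface theory to show that if a fibered knot $K \subset S^3$ of genus $g$ has a Legendrian representative $L$ with $\tb(L)+|\rot(L)| = 2g-1$, then every surgery on $K$ of slope $0<r<\tb(L)$ carries a co-oriented taut foliation. The analogous statement holds for the connected binding of an open book in any tight contact manifold. In particular, all slopes in $(0,2g-1)$ are realized on every fibered knot of maximal Thurston--Bennequin number $2g-1$. Lidman and Sivek conjectured that all L-space knots have this property, so their conjecture implies the foliation part of the L-space conjecture for positive surgeries on L-space knots. Finally, we read off an interval of foliated slopes from any strongly quasipositive braid word whose closure is a fibered knot.
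\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

A fibered knot in $S^3$ is strongly quasipositive exactly when its open book supports the tight contact structure \cite{Hedden}. Such knots are abundant. They include the positive braid knots and the knots with a positive L-space surgery (L-space knots). Banfield \cite{Banfield} showed that they also include every knot which is the closure of a braid $\delta P$, where $\delta$ is the dual Garside element and $P$ is a positive word in the Birman--Ko--Lee generators. These closures are the boundaries of positive Hopf-plumbed baskets; see also \cite{BodeTruol}.

A central open problem about these knots concerns their surgeries. The L-space conjecture \cite{BGW,Juhasz} predicts that an irreducible rational homology sphere carries a taut foliation if and only if it is not an L-space. (Our foliations are co-oriented and of class $C^0$.) The ``only if'' direction is a theorem \cite{OSgenus,Bowden,KR}. For a knot of genus $g$, no surgery of slope $0<r<2g-1$ is an L-space \cite{OSrational}, so each of these should carry a taut foliation unless it is reducible. For hyperbolic fibered strongly quasipositive knots, Roberts \cite{Roberts} constructed taut foliations for all $r<1$, a range that does not grow with the genus. The full range $r<2g-1$ has been reached for special families, notably by Krishna \cite{Krishna} for positive $3$-braids and recently by Nie \cite{Nie} for all positive braids.

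We will show that the missing foliations can be extracted from a Legendrian representative of the knot.

\begin{reptheorem}{thm:main}
Let $K\subset S^3$ be a fibered knot of genus $g$ and let $L$ be a Legendrian representative with $\tb(L)+|\rot(L)|=2g-1$. Then $S^3_r(K)$ carries a taut foliation for every rational number $r$ with $0<r<\tb(L)$.
\end{reptheorem}

A fibered knot has such representatives exactly when it is strongly quasipositive \cite{Hedden}. The statement can fail at $r=\tb(L)$, where the surgery may be an L-space or may be reducible. Theorem \ref{thm:general} is a version for arbitrary tight contact manifolds.

Write $\TB(K)$ for the maximal Thurston--Bennequin number.

\begin{repcor}{cor:lspace}
Let $K$ be a nontrivial fibered knot with $\TB(K)=2g-1$. Then $S^3_r(K)$ carries a taut foliation for $0\le r<2g-1$, and for all $r<2g-1$ if $K$ is hyperbolic. If $K$ is moreover an L-space knot, then a positive surgery on $K$ (any surgery, if $K$ is hyperbolic) carries a taut foliation if and only if it is not an L-space.
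\end{repcor}

Lidman and Sivek \cite{LS} conjectured that $\TB(K)=2g-1$ for every L-space knot. We do not prove this conjecture, and we do not address left-orderability. But for a given knot the hypothesis can be verified with a single front diagram. In Section \ref{section:examples} we apply it to all fibered positive knots, to divide knots, and to the Baker--Kegel L-space knots, the first of which is not a positive braid. We also treat the braids of \cite{Banfield}.

\begin{repcor}{cor:baskets}
Let $\beta\in B_b$ be a positive word in the Birman--Ko--Lee generators whose closure is a fibered knot $K$, and suppose that $k$ of its letters are Artin generators. Then $S^3_r(K)$ carries a taut foliation for $0<r<k-b$. This applies to every knot which is the closure of a word $\delta P$.
\end{repcor}

Our proof has three steps. In Section \ref{section:pages} we sweep out the complement of $L$ by convex pages, whose negative regions turn out to be unions of annuli. In Section \ref{section:foliations} we show that if the cores of these annuli can be oriented coherently, then the surgered manifold has a positive and a negative contact structure transverse to a common volume-preserving flow. A theorem of Massoni \cite{Massoni}, which builds on work of Colin and Firmo \cite{CF}, then gives the foliation. In Section \ref{section:orienting} we find the orientations, using the fact that there are no positive loops of Legendrian knots through the zero section of $J^1(S^1)$.

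The idea of performing surgery on a pair of contact structures is due to Massoni. Annular negative regions, and the compatibility of signs that tightness imposes on them, were studied for closed fibers by Honda, Kazez and Mati\'c \cite{HKM}.

\section{Convex pages in the complement of a Legendrian knot}
\label{section:pages}

In Sections \ref{section:pages} to \ref{section:orienting}, $K$ is the connected binding of an open book supporting a tight contact structure $\xi$ on a closed oriented manifold $Y$, and $L$ is a Legendrian knot with positive transverse push-off $K$ and $\tb(L)=n\geq 1$. Framings and slopes are measured against the pages. We use the standard tools of convex surface theory \cite{Giroux91,Honda00}: flexibility, Legendrian realization, Giroux's criterion, and the uniqueness of the tight structure on a ball and on a solid torus with two longitudinal dividing curves.

Let $\Sigma$ be a surface with area form $\omega$. The form $\iota_{X_t}\omega+u_t\,dt$ on $\Sigma\times\R$ is a positive contact form if and only if
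\begin{equation}\label{eq:contact}
D_{X_t}(u_t)-\omega(X_t,\dot X_t)>0,\qquad\text{where } D_X(u)=u\dv X-X(u).
\end{equation}
Thus a clockwise rotation of $X_t$ contributes positively. If $X$ and $u$ do not depend on $t$, the structure is \textbf{invariant}, with dividing set $\{u=0\}$ and regions $R_\pm=\{\pm u\geq0\}$. We call an invariant layer $\Sigma\times I$ a \textbf{collar}.

A bypass is attached along an arc $\gamma=\gamma_-\cup\gamma_+$, where $\gamma_\pm$ is properly embedded in $R_\pm$. We orient $\gamma$ so that $\gamma_-$ comes first. The bypass changes $R_-$ as follows:
\begin{equation}\label{eq:move}
\text{\parbox{.8\textwidth}{cut $R_-$ along $\gamma_-$, and join the right-hand side of the cut to the endpoint of $\gamma_+$ by a band along $\gamma_+$.}}
\end{equation}
The side can be checked against \eqref{eq:contact}. A bypass corresponds to a connection from a negative to a positive saddle, and integrating \eqref{eq:contact} along it shows that the separatrix of the negative saddle passes from the left to the right \cite{Giroux00}.

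\begin{fact}[Isotopy discretization, \cite{Giroux00,Honda02}]\label{fact:discretization}
Consider a contact structure on $\Sigma\times[0,1]$ which is invariant near $\partial\Sigma\times[0,1]$ and for which $\Sigma\times\{0,1\}$ is convex with Legendrian boundary. It is isotopic relative to the boundary to a finite stack of collars and bypass layers. Each bypass layer is invariant outside a disk neighborhood of its attaching arc.
\end{fact}

We now fix a model near $L$. Take a neighborhood $N=\R/\Z\times B$ with contact form $dz+p\,d\theta$, where $B$ is a disk around the origin of the $(p,z)$-plane. The orbits of the contact vector field $\partial_\theta$ have slope $n$, and $K$ is an orbit in $\{p>0\}$. Choose $\partial B$ to cross $\{p=0\}$ transversely in two points, with $dz/p$ smooth along $\partial B$. Then $\partial N$ is a convex torus ruled by Legendrian curves whose slope is determined by $\oint dz/p$. Deforming $\partial B$ near the two points gives this integral any value, so we may assume that the ruling has slope $0$.

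If $B_0\subset B\cap\{p>0\}$ is a disk around $K$ of area $A$ with respect to $p^{-2}dp\,dz$, then the torus over $\partial B_0$ has a linear characteristic foliation of slope $n-1/A$. Take $A=1/n$, and put
\[
E=Y\setminus\operatorname{int}N\quad\subset\quad E^+=Y\setminus\operatorname{int}(\R/\Z\times B_0).
\]
Isotope the fibration so that in $E^+\setminus E$ the pages are annuli with Legendrian boundary, transverse to $\partial_\theta$ and permuted by its flow. Let $F\subset F^+$ be the pages of $E\subset E^+$. In the annulus $F^+\setminus F$ the region $R_-$ is the preimage of $\{p\le 0\}$. It consists of $n$ half-disks, which we call \textbf{caps}. They meet $\partial F$ in $n$ arcs, which we call \textbf{gates}. We write
\[
E=F\times\R\,/\,(x,t+1)\sim(\varphi(x),t),
\]
where $\partial_t$ is a positive multiple of $\partial_\theta$ near $\partial E$. So $\varphi$ permutes the gates, and the orbits of $\partial_t$ on $\partial E$ are closed curves of slope $n$. By Moser's theorem we may assume that $\varphi$ preserves an area form $\omega$.

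\begin{definition}
A \textbf{state} is a compact subsurface $R\subset F$ which meets $\partial F$ in the gates and whose components are annuli with homotopically nontrivial cores. States are considered up to isotopy fixing $\partial F$.

The operation \eqref{eq:move} between two states is a \textbf{move} if the piece $U$ of $R\setminus\gamma_-$ on the right of $\gamma$ is a disk.
\end{definition}

If $\gamma_-$ joins the two sides of an annulus $c$, the move \textbf{destroys} $c$, and the side of $c$ on which $\gamma_+$ begins is \textbf{active}. If $\gamma_+$ ends on $U$, the move \textbf{creates} an annulus, and its active side is the one facing the cut. This is its left side when the core is oriented along $\gamma_+$. A move is a \textbf{death} if it only destroys, a \textbf{birth} if it only creates, a \textbf{slide} if it does both, and a \textbf{transfer} if it does neither. The reverse of a move is a move for the opposite orientation of $F$. Reversal exchanges creation and destruction and preserves active sides.

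Make one page of $E$ convex and apply Fact \ref{fact:discretization}. The negative regions of the collars in the infinite cyclic cover form a sequence $(R_i)_{i\in\Z}$ with $R_{i+M}=\varphi^{-1}(R_i)$ for some $M \geq 1$. We call any sequence with this property \textbf{periodic}. All layers extend invariantly over $F^+\setminus F$, and the negative region in $F^+$ is $R_i$ together with the caps.

Two remarks will be used repeatedly. First, the Reeb flow of the open book identifies the infinite cyclic cover of $Y\setminus K$ with
\begin{equation}\label{eq:contactization}
(\operatorname{int}F\times\R,\ \ker(dz+\lambda)),\qquad d\lambda>0.
\end{equation}
Hence every cover of $E^+$ is tight, and no convex page in such a cover has a contractible dividing curve. Second, the collars in $E^+$ can be made as long as we like. Indeed, this amounts to multiplying $u$ by a positive function of $t$. The vector field in Gray's argument is then tangent to the characteristic foliations of the pages, hence to $\partial E^+$.

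\begin{lemma}\label{lemma:states}
Each $R_i$ is a state, and none of its annuli is parallel to $\partial F$. After absorbing into the collars some layers which are invariant over $F^+$ and do not change the state, every remaining bypass is a move. The layer of a transfer is invariant over $F^+$. For a slide, the union of the destroyed annulus and the band is a $\pi_1$-injective pair of pants or one-holed torus.
\end{lemma}

\begin{proof}
Extend $F^+$ to a Seifert surface of $K$, transverse to $\partial_\theta$ away from $K$. Counting singularities gives $\slk(K)=-\chi(F)+2\chi(R_i)$. A binding has $\slk(K)=-\chi(F)$, so $\chi(R_i)=0$. As there are no contractible dividing curves, all components of $R_i$ are essential annuli.

If some of them were parallel to $\partial F$, the outermost one would contain all the gates, and $F\setminus R_i$ would have a disk component between two consecutive gates. Extend $F$ into $N$ over $\{p\geq0\}$ instead of $\{p\le 0\}$. The frontier of this disk closes up to a contractible dividing curve, contradicting the tightness of $\xi$.

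Consider a bypass for which $U$ is not a disk. Then the piece $U'$ on the left of $\gamma$ is a disk. In the universal cover of $F^+$, attach a single lift of the bypass. Unless the lift of $\gamma_+$ ends on the adjacent lift of $U'$, we obtain a contractible dividing curve. So $\gamma_+$ and an arc in $U'$ bound a disk $\Delta\subset F$. Both the old and the new state are isotopic to the union of $R_i$, the band and $\Delta$. The layer is supported over a neighborhood of $U'$, its caps and $\Delta$. This is a disk in $F^+$ containing a single dividing arc, so the layer is invariant by uniqueness on the ball.

Next consider a slide for which the union of the annulus and the band is not $\pi_1$-injective. The new core is essential, so $\gamma_+$ cuts off a disk on its left. Such a bypass is trivial: the state does not change and the layer is invariant \cite{Honda02}. Finally, in a transfer $\gamma_-$ cuts off the disk $U$ with its caps, and $\gamma_+$ ends elsewhere. This is a trivial bypass on $F^+$.
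\end{proof}

\section{Detecting taut foliations}
\label{section:foliations}

We will produce foliations with the following theorem of Massoni.

\begin{fact}[\cite{Massoni}]\label{fact:massoni}
Let $\xi_+$ and $\xi_-$ be a positive and a negative co-oriented contact structure on a closed oriented $3$-manifold. If some volume-preserving vector field is positively transverse to both, then the manifold carries a taut foliation.
\end{fact}

An \textbf{oriented state} is a state with an orientation of each core. Its \textbf{chambers} are the components of the complement of the cores in $F$.

\begin{definition}
A move between oriented states is \textbf{coherent} if a destroyed annulus has its active side on the right, a created annulus has its active side on the left, and all other annuli keep their orientations.

A \textbf{coherent sequence} is a periodic sequence of oriented states in which consecutive states are isotopic or related by a coherent move. An oriented curve $a$ is a \textbf{barrier} for it if, for all large $i$, the $i$-th state has a core which is isotopic to $a$ as an oriented curve and has different chambers on its two sides.
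\end{definition}

\begin{prop}\label{prop:foliation}
If there is a coherent sequence without barriers, then $Y_r(K)$ carries a taut foliation for every rational $r$ with $0<r<n$.
\end{prop}

The proof does not use $\xi$. Instead we build a new contact structure from a loop of vector fields on $F$ all of whose zeros have positive divergence.

Call a vector field on an annulus a \textbf{funnel} if it points inward along the boundary and every orbit converges to a single hyperbolic closed orbit. A vector field $X$ on $F$ is \textbf{adapted} to the oriented state $R$ if
\begin{itemize}
\item $X$ points inward along $\partial F$;
\item there is a function $u$ with $D_X(u)>0$ and $R=\{u\le0\}$;
\item on each annulus of $R$, $X$ is a funnel whose closed orbit has the given orientation.
\end{itemize}
The first two conditions make $X$ point into $R$, and make $X/|u|$ contract area inside $R$. So $X$ is automatically a funnel on each annulus where it has no zeros. Being adapted is an open condition, and all zeros of an adapted field have positive divergence.

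We need three standard observations, cf.\ \cite{Giroux91}.
\begin{enumerate}[label=(\alph*)]
\item On a compact set, $X$ has positive (negative) divergence for some area form if $\dv X$ has positive (negative) integral against every invariant probability measure supported there. This follows from the Hahn--Banach theorem. In particular, a funnel has negative divergence for some area form.
\item Suppose that $X$ points into $R$ along its frontier, and has negative divergence on $R$ and positive divergence on $\overline{F\setminus R}$, each for some area form. Then a function $u$ as above exists. Indeed, write the two area forms as $\omega/|u_\pm|$ with $\pm u_\pm>0$, so that $D_X(u_\pm)>0$. If $h$ is a defining function for $R$, then $D_X(h)>0$ near the frontier. For large $C$, take a smoothing of the function equal to $\max(Ch,u_-)$ on $R$ and to $\min(Ch,u_+)$ elsewhere.
\item Let $S\subset F$ be a subsurface meeting $\partial F$ in the gates. After rescaling, a vector field on $S$ which points inward extends to $F$, inward along $\partial F$ and with positive divergence on $\overline{F\setminus S}$. To see this, extend it near $\partial F$. Rescale it so that the divergence is positive along the boundary of each complementary component and the total flux out of that component is positive. Then apply Stokes' theorem.
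\end{enumerate}

\begin{lemma}\label{lemma:connected}
The vector fields adapted to an oriented state $R$ form a non-empty path-connected set.
\end{lemma}

\begin{proof}
By (a)--(c), any choice of correctly oriented funnels on $R$ extends, after rescaling, to an adapted field.

Suppose that $X_0,X_1$ are adapted, with functions $u_0,u_1$, and never point in opposite directions on $R$. The function $f=u_0/u_1$ is smooth and positive, and $D_{fX_1}(u_0)=f^2D_{X_1}(u_1)>0$. So the segment from $X_0$ to $fX_1$ consists of adapted fields, and $X_0$ is connected to $X_1$.

By subdividing a path of funnels into short pieces, it remains to connect any two funnels with the same orientation. Push the annulus along the flow lines into a thin neighborhood of the closed orbit, and interpolate linearly there. This deforms any funnel to the pull-back of $\partial_x-y\partial_y$ under an identification with $S^1\times[-1,1]$ (the corners at the gates play no role). All identifications respecting the orientations of the annulus and of its core are isotopic.
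\end{proof}

\begin{lemma}\label{lemma:rotation}
Let $R'$ be obtained from $R$ by a coherent move. After isotopies of $R$ and $R'$, there is a path $X_t$ from a field adapted to $R$ to a field adapted to $R'$ with the following properties. Each $X_t$ points inward along $\partial F$, all zeros have positive divergence, and $\omega(X_t,\dot X_t)<0$ away from the zeros.
\end{lemma}

\begin{proof}
Regard $R$ as a thickened directed graph, consisting of the oriented cores and of trees which lead from the gates towards them. By coherence, and because $U$ is a disk, the graph can be chosen to cross $\gamma_-$ once, from right to left. (If $U$ contains no gate, we may have to add a free edge.) Let $v$ be a point on the graph just before the crossing, and let $e$ be the edge leaving $v$. Add a second edge $e'$ from $v$ along $\gamma_+$. It leaves $v$ to the right of $e$. Let $S$ be the thickening of the enlarged graph. Deleting $e'$ gives $R$. Deleting $e$ gives $R'$, with the correct orientations.

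On $S$ take a vector field which points inward, runs along the edges and contracts transversely to them. Give it one zero, a saddle of positive divergence in the fork between $e$ and $e'$. One stable separatrix comes from the boundary of $S$ between $e$ and $e'$, and the other comes from the edge entering $v$.

On the entering edge choose a box $[0,1]\times[-1,1]$ spanning the width of $S$, with $e$ on the side $y>0$, and such that the separatrix passes through $(1,0)$. Define $X$ and $X'$ by changing the field in the interior of the box to
\[
X=\partial_x+f\,\partial_y,\qquad X'=\partial_x+f'\,\partial_y,\qquad f'\le f .
\]
Choose $f$ so that all orbits entering through $\{0\}\times[-1,1]$ leave with $y>0$, and $f'$ so that they all leave with $y<0$. Make the contraction before the box so strong that all return maps along directed cycles are contractions. Extend both fields in the same way to $F$, using (c).

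For $X$, the stable separatrices form an arc across $S$ which severs $e'$. Removing a suitable neighborhood of this arc from $S$ leaves a state isotopic to $R$, on which $X$ consists of correctly oriented funnels. Every invariant measure in its complement is supported on the saddle and $F\setminus S$. So $X$ is adapted by (a) and (b). For $X'$ the separatrices sever $e$, and $X'$ is adapted to $R'$ in the same way.

We have $\omega(X,X')\le0$. Let $X_t$ be $(1-t)X+tX'$, rotated clockwise through the angle $\kappa t$. For small $\kappa>0$ this path has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:foliation}]
\emph{Step 1: a positive contact structure on $E$.} By the two lemmas, the sequence gives a smooth $\varphi$-periodic family $X_t$. It alternates between \emph{adapted intervals}, in which $X_t$ is adapted to a state moving by isotopy, and \emph{rotating intervals} given by Lemma \ref{lemma:rotation}.

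On the adapted intervals, let $u_t$ be a large multiple of a function as in the definition of an adapted field. On the rotating intervals, let $u_t$ be a small constant $\epsilon>0$. In both cases \eqref{eq:contact} holds. Near the ends of a rotating interval $X_t$ is still adapted and both choices satisfy \eqref{eq:contact}, so we can interpolate linearly between them there. We obtain a positive contact form $\alpha_+$ on $E$. Since $u_t>0$ at the zeros of $X_t$, the form $\alpha_+$ is nowhere a negative multiple of $dt$.

The characteristic foliation of $\partial E$ is transverse to the fibers, because $X_t$ points inward. In the limit $\epsilon=0$, the orbits of $\partial_t$ through the endpoints of the gates are closed leaves of slope $n$. Use coordinates $(y,t)\in(\R/\Z)^2$ on $\partial E$, where $\partial_y$ orients $\partial F$ and the circles $y=\mathrm{const}$ are meridians of $K$. Slope $r$ then means $dy/dt=1/r$. For small $\epsilon$, the translation number of the foliation is close to $1/n$, so it lies in $(0,1/r)$. Replace $y$ by its average over a long segment of the leaf through the point. In this new coordinate, $\alpha_+|_{\partial E}$ is a positive multiple of
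\[
-dy+v_+\,dt,\qquad\text{with } 0<v_+<1/r .
\]
Choose a coordinate $s$ near $\partial E$ with $X_t=-\partial_s$, and extend $y$ to be constant along $X_t$. The same expression then holds near $\partial E$, and the contact condition reads $\partial_sv_+>0$.

\emph{Step 2: closed transversals.} Call a path \emph{ascending} if both $\alpha_+$ and $dt$ are positive on it. We claim that every point $q\in E$ lies on an ascending loop. We work in $F\times\R$. There is an ascending vector field tangent to the boundary. So it suffices to show that an entire level $F\times\{t\}$ can be reached from $q$ by ascending paths.

Suppose that $X_t$ is adapted, and use its closed orbits in $R$ as the cores. The points attracted to a core from one side form an annulus, which we call a basin. Any two points of a basin are joined by a spiral arc on which $\iota_{X_t}\omega>0$. Traversed quickly, such an arc is ascending. In the same way we can cross a core from its right to its left.

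For each component $Q$ of $F\setminus R$, let $Q_0$ be $Q$ minus a thin neighborhood of its frontier, so that $Q\setminus Q_0$ lies in the basins. If the multiple chosen in Step 1 is large enough, then any prescribed compact family of paths with $dt>0$ in the sets $Q_0$, during the adapted intervals, is ascending. A chamber is a connected union of basins and sets $Q_0$. We conclude the following. If a point of a chamber is reached at the end of one period with $u_t\equiv\epsilon$, then the whole chamber is reached at the beginning of the next such period. So is every chamber that can be entered from it by crossing cores from right to left.

Let $V_i$ be the closure of the union of the chambers of the $i$-th state which are not reached in this way. It is an essential subsurface, different from $F$ for large $i$, and it lies to the right of each core in its frontier. While $u_t\equiv\epsilon$, all vertical segments are ascending. So every chamber of the next state which is not contained in $V_i$ is reached, and $V_{i+1}\subset V_i$ up to isotopy. If no $V_i$ were empty, a nested sequence of their components would eventually be constant up to isotopy, and one of its frontier curves would be a barrier. Hence some $V_i$ is empty, which proves the claim.

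\emph{Step 3: the negative contact structure and the filling.} Following Thurston and Winkelnkemper \cite{TW}, choose a $1$-form $\eta$ on $E$ with $d\eta>0$ on the fibers and $\eta=e^sdy$ near $\partial E$. For small $\epsilon'>0$, the form $\alpha_-=dt-\epsilon'\eta$ is a negative contact form. Near $\partial E$ it is a positive multiple of $-dy+v_-\,dt$, with $v_->1/r$ and $\partial_sv_-<0$. By Step 2, $E$ is covered by finitely many thin tubes foliated by ascending loops. Take $\epsilon'$ so small that $\alpha_-$ is positive on these loops.

Now attach the solid torus of the $r$-filling, with $s$ increasing towards its core. Extend $v_+$ as an increasing and $v_-$ as a decreasing function of $s$, with $v_\pm=1/r\mp\rho^2$ near the core, where $\rho$ is the radial coordinate. The closed form $-dy+dt/r$ vanishes on the new meridian and $dt$ does not. Therefore $-dy+v_\pm\,dt$ extend over the core as smooth contact forms of opposite signs. The circle action on the solid torus whose orbits are the curves $y=\mathrm{const}$ is positively transverse to both, since $v_\pm>0$.

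So every point of $Y_r(K)$ lies on a loop positively transverse to $\ker\alpha_+$ and $\ker\alpha_-$. A thin tube around such a loop supports a divergence-free vector field which is non-zero along the loop and is positively transverse to both structures wherever it is non-zero. A finite sum of these fields satisfies the hypothesis of Fact \ref{fact:massoni}.
\end{proof}

\section{Orienting the annuli}
\label{section:orienting}

We return to the sequence $(R_i)$ of Lemma \ref{lemma:states}. It need not admit coherent orientations, because an annulus may be created and later destroyed with the same active side. We will show that this can always be repaired.

A Legendrian isotopy is \textbf{positive} if the contact form is positive on its velocity. Give $J^1(S^1)$ the contact form $dz+p\,d\theta$.

\begin{fact}[\cite{Chekanov,CN,CFP}]\label{fact:order}
Let $\Lambda_s$ be a positive isotopy in $J^1(S^1)$ with $\Lambda_0$ Legendrian isotopic to the zero section. Then $\Lambda_s$ is not a loop. Moreover, there is an increasing function $\ell(s)$ such that $\Lambda_s$ contains a point with $p=0$ and $z=\ell(s)$.
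\end{fact}

The function $\ell$ is a minimax value of a family of generating functions. By \cite{DG}, the hypothesis on $\Lambda_0$ holds whenever $\Lambda_0$ is smoothly isotopic to the zero section and has $\tb=0$.

Let $a\subset F$ be an essential curve which is not parallel to $\partial F$, and let $W_a$ be the cover of $Y\setminus K$ with fundamental group $\langle a\rangle$.

\begin{lemma}\label{lemma:order}
Let $\Lambda\subset W_a$ be a Legendrian core curve of a lifted page, with zero twisting relative to the page. Let $\tau$ be either the identity or a deck transformation of $W_a$ which lowers the pages by a positive number of periods. Then there is no positive isotopy from $\Lambda$ to $\tau(\Lambda)$.
\end{lemma}

\begin{proof}
By \eqref{eq:contactization}, $W_a$ is the contactization of an exact symplectic open annulus. Both ends of this annulus have infinite area, because $a$ is not peripheral. So it is exact symplectomorphic to $T^*S^1$, and $W_a\cong J^1(S^1)$. This identification changes $z$ by a function on the annulus, which is bounded on the circle $\{p=0\}$. Fact \ref{fact:order} applies to $\Lambda$, and settles the case $\tau=\mathrm{id}$.

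Otherwise, $\tau$ lowers the coordinate $z$ of \eqref{eq:contactization} by at least a fixed positive amount, since the return time of the Reeb flow is bounded below. Concatenating the images of the isotopy under the powers of $\tau$ would give $\ell\to-\infty$, a contradiction.
\end{proof}

Positive isotopies arise from \textbf{folds} \cite{Honda00}. Suppose that a convex surface $\Sigma'$ has a circle of positive singularities, with neighborhood modeled on $\{z=0\}\subset J^1(S^1)$. Push $\Sigma'$ down in its invariant neighborhood. In the $(p,z)$-plane, replace a segment of the pushed-down line by an S-shaped or a Z-shaped arc which crosses $\{p=0\}$ at heights $z_1<z_2<z_3<0$. The resulting convex surface $\Sigma$ has one additional annulus of $R_-$, whose core is the circle over $z_2$. The circles over $z_1$ and $z_3$ lie in $R_+$, on the two sides of this annulus. We call the side of $z_1$ the \emph{low side}; either side can be made the low side by the choice of shape. The circles over $[z_1,z_2]$ form a positive isotopy from the low side to the core, inside the layer between $\Sigma$ and $\Sigma'$.

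\begin{lemma}\label{lemma:fold}
Consider a bypass on a convex page in a cover of $E^+$, such that $\gamma_-$ spans an annular component $c$ of $R_-$. Suppose that $\gamma_+$ ends on another component of $R_-$, and that the region of $R_+$ on the non-active side of $c$ is also adjacent to a component of $R_-$ other than $c$. Then, up to collars and isotopy, the bypass layer is the layer of a fold along $c$ whose low side is the active side.
\end{lemma}

\begin{proof}
By the hypotheses, $c\cup\gamma$ lies in an annulus $A$ with Legendrian boundary whose dividing set consists of $\partial c$ and one boundary-parallel arc at each end. The layer is supported over $A$, and after the bypass only the two arcs remain.

In the annulus with only these two arcs the core is non-isolating. Realize it as a circle of singularities and fold, with the low side on the active side. Consider a convex meridian disk of the fold layer which contains $\gamma$ in its boundary and agrees with $\{\theta=\mathrm{const}\}$ near the fold. The segment $[z_1,z_2]$ is a boundary-parallel dividing arc on this disk. It yields a bypass centered on the dividing curve between the circles over $z_1$ and $z_2$, that is, a bypass along $\gamma$.

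What remains of the fold layer after this bypass is a tight $A\times I$ with the two arcs at the top and at the bottom. It is a solid torus with two longitudinal dividing curves, so it is invariant.
\end{proof}

Fix an isotopy class $a$ of cores which occurs in the sequence, and name its sides \emph{west} and \emph{east}. A \textbf{life} of $a$ is a maximal interval of indices $i$ such that each $R_i$ has an annulus in the class $a$, and each step within the interval leaves at least one such annulus undestroyed. An \textbf{event} of the life is a creation or destruction of one of its annuli. This includes the creation which begins the life and the destruction which ends it.

At level $i$ of a life, list the annuli of class $a$ from west to east. In the cover $W_a$ they alternate with components of $R_+$:
\[
Q_0,\ c_1,\ Q_1,\ \dots,\ c_k,\ Q_k .
\]
An event is \textbf{western} if its active side faces $Q_0$, \textbf{eastern} if it faces $Q_k$, and \textbf{inner} otherwise. By the last statement of Lemma \ref{lemma:states}, the events of a slide are never inner.

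Only finitely many lives contain a given index. So a life which is not finite coincides with one of its translates by a positive number of periods, and in particular is all of $\Z$.

\begin{lemma}\label{lemma:twosided}
Every life has both a western and an eastern event.
\end{lemma}

\begin{proof}
Suppose that there is no western event. Call $c_1,Q_1,\dots,c_k,Q_k$, at all levels of the life, the \emph{strands}. We omit $Q_0$. Each strand is given a successor as follows.
\begin{enumerate}[label=(\roman*)]
\item If $c_j$ is destroyed in the step above its level, with active side facing $Q$, then the successor of $Q$ is $c_j$.
\item If $c_j$ is created in the step below its level, with active side facing $Q$, then the successor of $c_j$ is $Q$.
\item Across each step, match the remaining strands of the two levels in their order from west to east. The successor of a strand $Q_j$ is its partner one level up, and the successor of a strand $c_j$ is its partner one level down.
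\end{enumerate}
Since $Q\neq Q_0$ in (i) and (ii), this is a permutation of the strands.

Say that a Legendrian curve in $W_a$ \emph{represents} a strand if it lies in the collar of that level and projects to an embedded core curve of the strand. The lifted regions of $R_\pm$ carry the primitive $\lambda=\iota_X\omega/u$, and a core curve is the projection of a representative exactly when $\int\lambda=0$. The area of $d\lambda$ is infinite near every dividing arc. So a core curve can be made exact by a finger move, provided it can reach the dividing set on both of its sides.

\emph{Claim: there is a positive isotopy from some representative of each strand to some representative of its successor.}

For (i), work in $W_a$ and attach only the lift of the bypass which crosses $c_j$. The lift of $\gamma_+$ ends on another component of $R_-$. This is clear for a death, and follows from $\pi_1$-injectivity for a slide. The region on the other side of $c_j$ is adjacent to another component as well. Indeed, its image in $F^+$ is either an annulus between two annuli of the state, or has non-cyclic fundamental group, because $a$ is not peripheral. Lemma \ref{lemma:fold} now provides the isotopy. Case (ii) is the same upside down: the circles over $[z_2,z_3]$ lead from the core to the active side.

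For (iii), it suffices to find an exact core curve over which the layer is invariant. Vertical translation is then a positive isotopy, upwards over $R_+$ and downwards over $R_-$. For a strand $c_j$, take a curve in the interior of the annulus. For a strand $Q_j$, there is nothing to do at a transfer, and two cases remain.

Suppose that the move is a slide, or the death or birth of an annulus of class $a$. If the strand lies on the non-active side of the annulus which dies or is born, take a curve next to that annulus. Otherwise take a curve just east of a surviving annulus. This curve misses the attaching arc of the move (of the reverse move, for a birth). Since $a$ is not peripheral, its lift reaches the dividing set on both sides without meeting the lifts of that arc.

Suppose finally that the move is the death of an annulus $d$ of another class; a birth is symmetric. Here $\gamma_+$ may end on $c_k$ and cross every core curve of $Q_k$, so we first replace the bypass by a fold. If Lemma \ref{lemma:fold} does not apply in $F^+$, then the region on the non-active side of $d$ has only one dividing curve on its boundary. This region has positive genus, since $d$ is essential and not peripheral. In that case pass to the double cover dual to a non-separating curve in the region. The cover $W_a$ factors through the corresponding cover of the layer, and Lemma \ref{lemma:fold} applies to the two lifts of the bypass in turn. Either way, the layer becomes invariant outside thin neighborhoods of the lifts of $d$. Take a curve just east of $c_j$. As $d$ is not parallel to $a$, its lift reaches the dividing set on both sides while avoiding these neighborhoods. This proves the claim.

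Any two exact embedded core curves in an annulus are isotopic through such curves. So any two representatives of a strand are Legendrian isotopic over that strand, and adding a fast vertical translation makes the isotopy positive. A strand $Q_j$ is entered at the bottom of its collar and left at the top, and a strand $c_j$ is entered at the top and left at the bottom. After lengthening the collars, we can therefore concatenate the isotopies of the claim along any finite chain of successors.

If the life is finite, the permutation has a cycle, and we obtain a positive loop. If the life is infinite, it is invariant under a deck transformation $\tau$ of $W_a$ which lowers the pages and preserves west and east. Modulo $\tau$ there are finitely many strands. Across each step, as many strands go up as go down. So some cycle modulo $\tau$ has non-positive total displacement, and it gives a positive isotopy from a representative $\Lambda$ to $\tau^m(\Lambda)$ with $m\geq0$. Both conclusions contradict Lemma \ref{lemma:order}. The argument for eastern events is symmetric.
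\end{proof}

\begin{prop}\label{prop:coherent}
There is a coherent sequence without barriers.
\end{prop}

\begin{proof}
Let $\overline R_i$ be obtained from $R_i$ by merging each family of parallel annuli into a single annulus. An inner event, or a transfer between parallel annuli across the annulus separating them, does not change $\overline R_i$. We will orient the $\overline R_i$ and join them by coherent moves. The following two coherent moves are always available.
\begin{itemize}
\item \emph{Merging.} An annulus whose right side faces an adjacent parallel annulus can be destroyed onto it, along an arc running straight across.
\item \emph{Splitting.} On either side of an annulus $c$ we can create a parallel annulus whose left side faces $c$ and which takes over the gates on that side. Let $\gamma_-$ cut off a disk $U$ containing all of that side except a short arc free of gates, and let $\gamma_+$ pass over this arc and end on $U$.
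\end{itemize}

Consider any step which we have not yet accounted for. We replace it by three operations on $\overline R_i$. If the step destroys one of several parallel annuli, we first split off a copy. We then perform the original move. If it creates an annulus parallel to a surviving one, we finally merge the two.

Let us track the orientation of the merged annulus of a life. Consider a western or eastern event, on the side $\sigma$, which neither begins nor ends the life.

The orientation can always be \emph{kept}. For a destruction, split off a copy on the side $\sigma$. Its right side is $\sigma$, as coherence requires. For a creation, the new annulus has left side $\sigma$, so its right side faces the old annulus, and we merge it onto the old one.

If $\sigma$ is the right side of the merged annulus, the orientation can also be \emph{reversed}. For a destruction, split off a copy on the side opposite to $\sigma$ and destroy the original. For a creation, merge the old annulus onto the new one. In both cases the survivor has left side $\sigma$.

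A finite life must start with the orientation for which its first event is on the left, and must end with the one for which its last event is on the right. If these two events are on opposite sides, keep the orientation throughout. If they are on the same side, Lemma \ref{lemma:twosided} gives an event on the other side, which is then the right side. Reverse the orientation at the first such event. In an infinite life, reverse the orientation whenever possible, so that the left side is always that of the latest western or eastern event. These rules are periodic, and so we obtain a coherent sequence.

It remains to exclude a barrier $a$. If $a$ has an infinite life, its orientation in $\overline R_i$ changes infinitely often, by Lemma \ref{lemma:twosided}. If $a$ is missing from $R_i$ for arbitrarily large $i$, it is not a barrier either. Otherwise there are arbitrarily late slides which destroy the only annulus of class $a$ and create another one. In such a slide the two cores are isotopic boundary curves of the pair of pants of Lemma \ref{lemma:states}. They cobound an annulus outside the pair of pants, and this annulus contains no other core. So the destroyed core has the same chamber on both sides, and again $a$ is not a barrier.
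\end{proof}

\section{Surgeries on fibered strongly quasipositive knots}

\begin{theorem}\label{thm:general}
Let $K$ be the connected binding of an open book supporting a tight contact structure on a closed oriented $3$-manifold $Y$, and let $L$ be a Legendrian knot whose positive transverse push-off is $K$. Then $Y_r(K)$ carries a taut foliation for every rational number $r$ with $0<r<\tb(L)$.
\end{theorem}

\begin{proof}
Combine Proposition \ref{prop:coherent} and Proposition \ref{prop:foliation}.
\end{proof}

In $S^3$, bindings are recognized by a theorem of Etnyre and Van Horn-Morris.

\begin{fact}[\cite{EVHM}]\label{fact:evhm}
A fibered transverse knot of genus $g$ in the standard contact $S^3$ with self-linking number $2g-1$ is the binding of an open book supporting the standard contact structure.
\end{fact}

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a fibered knot of genus $g$ and let $L$ be a Legendrian representative with $\tb(L)+|\rot(L)|=2g-1$. Then $S^3_r(K)$ carries a taut foliation for every rational number $r$ with $0<r<\tb(L)$.
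\end{theorem}

\begin{proof}
Orient $L$ so that $\rot(L)\le0$. This does not affect the surgeries. The positive transverse push-off then has self-linking number $2g-1$. Now apply Fact \ref{fact:evhm} and Theorem \ref{thm:general}.
\end{proof}

\begin{cor}\label{cor:lspace}
Let $K$ be a nontrivial fibered knot with $\TB(K)=2g-1$. Then $S^3_r(K)$ carries a taut foliation for $0\le r<2g-1$, and for all $r<2g-1$ if $K$ is hyperbolic. If $K$ is moreover an L-space knot, then a positive surgery on $K$ (any surgery, if $K$ is hyperbolic) carries a taut foliation if and only if it is not an L-space.
\end{cor}

\begin{proof}
By the Bennequin inequality, a representative with $\tb=2g-1$ has $\rot=0$. So Theorem \ref{thm:main} covers the positive slopes. The $0$-surgery fibers over the circle. If $K$ is hyperbolic, the negative slopes are covered by \cite{Roberts}, since $K$ is strongly quasipositive. A manifold with a taut foliation is not an L-space \cite{OSgenus,Bowden,KR}, and all surgeries of slope $r\geq2g-1$ on an L-space knot are L-spaces \cite{OSrational}.
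\end{proof}

The interval in Theorem \ref{thm:main} cannot be enlarged in general. Corollary \ref{cor:lspace} shows this when $\tb(L)=2g-1$. For an example with $\tb(L)<2g-1$, take the $(2,1)$ cable of the right-handed trefoil, which has genus $2$. A Legendrian divide on a convex torus of slope $1/2$ around the trefoil represents it with $\tb=2$, and $|\rot|=1$ by parity and the Bennequin inequality. So the theorem gives all slopes in $(0,2)$. The surgery of slope $2$ is a nontrivial connected sum and has no taut foliation.

\section{Hopf-plumbed baskets and other examples}
\label{section:examples}

Recall that the Birman--Ko--Lee generators of $B_b$ are
\[
a_{j,i}=(\sigma_{j-1}\cdots\sigma_{i})(\sigma_{i+1}^{-1}\cdots\sigma_{j-1}^{-1}),\qquad i<j,
\]
so that $a_{i+1,i}=\sigma_i$, and that $\delta=\sigma_{b-1}\cdots\sigma_1$. If a positive word of length $l$ in these generators closes up to a knot, then $2g-1=l-b$.

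\begin{cor}\label{cor:baskets}
Let $\beta\in B_b$ be a positive word in the Birman--Ko--Lee generators whose closure is a fibered knot $K$, and suppose that $k$ of its letters are Artin generators. Then $S^3_r(K)$ carries a taut foliation for $0<r<k-b$. This applies to every knot which is the closure of a word $\delta P$.
\end{cor}

\begin{proof}
Draw $\beta$ as a horizontal front and close it up with $b$ nested arcs, which adds $2b$ cusps. In a letter $a_{j,i}$, the first factor is a strand descending over its neighbors, and this needs no cusps. The second factor is a strand rising over its neighbors. It is present only if $j>i+1$, and we draw it as one zigzag with two upward cusps. There are $l-k$ zigzags and the writhe is $l$. Hence
\[
\tb=l-b-(l-k)=k-b,\qquad|\rot|=l-k,
\]
and $\tb+|\rot|=2g-1$. Now apply Theorem \ref{thm:main}. The closure of $\delta P$ is fibered by \cite{Banfield}.
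\end{proof}

Fix $b$ and choose the letters of $\beta$ uniformly at random. As $l\to\infty$, the word contains $\delta$ with probability tending to $1$, and $k/l\to2/b$ in probability. So for almost all strongly quasipositive $b$-braids which close up to knots, we obtain an interval of foliated slopes that grows linearly with the genus.

Baker and Kegel \cite{BK} showed that the closures of the $4$-braids
\[
\beta_m=(\sigma_2\sigma_1\sigma_3\sigma_2)^{2m+1}\sigma_1^{-1}\sigma_2\sigma_1^2\sigma_2,\qquad m\geq1,
\]
are hyperbolic L-space knots, and that the first of them is not the closure of any positive braid.

\begin{cor}\label{cor:families}
The conclusions of Corollary \ref{cor:lspace} hold for every nontrivial fibered knot with a positive diagram, for every nontrivial knot of an A'Campo divide, and for the closures of the braids $\beta_m$. In particular, a surgery on the closure of $\beta_m$ carries a taut foliation if and only if it is not an L-space.
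\end{cor}

\begin{proof}
Positive knots satisfy $\TB=2g-1$ by \cite{Tanaka}. Divide knots are fibered, with genus equal to their slice genus \cite{ACampo}, and they satisfy $\TB=2g-1$ by \cite{Ishikawa}.

Since $\sigma_1^{-1}\sigma_2\sigma_1=a_{3,1}$, the braid $\beta_m$ is strongly quasipositive. So $2g-1=w-4$, where $w$ is its exponent sum. The product of $\beta_m$ with a full twist is a positive braid with $w+12$ crossings. Use this product as the pattern of a Legendrian satellite of the unknot with $\tb=-1$. The contact framing removes the full twist again. So the satellite represents the closure of $\beta_m$, and it has $\tb=-16+(w+12)=2g-1$.
\end{proof}

\end{document}
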